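\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\d{{\rm d}}\def\e{{\rm e}}\def\vv{\varepsilon}

\title{{\bf Singular Stochastic Differential Equations with Endpoint Critical Drifts}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For SDEs on $\R^d$, $d\ge 2$, with additive Brownian noise, it is proved that all drifts in $L^q([0,T];L^p)$, $p<\infty$, admit weak solutions if and only if $p>d$ and $\frac dp+\frac1q\le1$. At the endpoint $(p,q)=(d,\infty)$ of the Ladyzhenskaya--Prodi--Serrin condition, both weak existence and weak uniqueness can fail, for every initial distribution. This settles the borderline case left open by R\"ockner and Zhao.
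\end{abstract}

\section{Introduction}

Since the work of Zvonkin \cite{Z} and Veretennikov \cite{V}, Brownian noise has been known to restore well-posedness to differential equations with irregular vector fields. A basic question is how much integrability of the vector field this effect requires.

Let $d\ge2$ and $T>0$. We study the SDE
\begin{equation}\label{E}
\d X_t=b_t(X_t)\,\d t+\d W_t,\qquad t\in[0,T],
\end{equation}
where $W$ is a $d$-dimensional Brownian motion and $b:[0,T]\times\R^d\to\R^d$ is a Borel function in
$$L^p_q:=L^q([0,T];L^p(\R^d)).$$

\begin{defn}
A weak solution of \eqref{E} is a pair $(X,W)$ on a filtered probability space such that $W$ is a Brownian motion for the filtration, $X$ is continuous and adapted, and almost surely
$$\int_0^T|b_s(X_s)|\,\d s<\infty,\qquad X_t=X_0+\int_0^tb_s(X_s)\,\d s+W_t,\quad t\in[0,T].$$
Weak uniqueness holds for an initial distribution $\nu$ if $X$ has the same law for all weak solutions with $X_0\sim\nu$.
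\end{defn}

\paragraph{Remark 1.1.} The earlier results closest to ours are as follows.

(1) Krylov and R\"ockner \cite{KR} proved strong well-posedness when $\frac dp+\frac2q<1$. The scaling critical line $\frac dp+\frac2q=1$ is the Ladyzhenskaya--Prodi--Serrin condition. It was studied in \cite{BFGM}, and for $p>d\ge3$ R\"ockner and Zhao \cite{RZ1,RZ2} obtained weak and strong solutions, unique among those obeying Krylov type estimates. For non-uniqueness in supercritical classes see \cite{K1,GG}.

(2) At the endpoint $(p,q)=(d,\infty)$, the known results need an extra hypothesis. The norm or the form-bound of $b$ lies below a threshold \cite{BFGM,KM,KV}, or $b$ is independent of time \cite{K2}, or $b\in C([0,T];L^d)$ \cite{RZ1}, or $b$ is divergence free \cite{RZ1,RZZ}. The case of a general $b\in L^d_\infty$ is explicitly left open in \cite{RZ1}. The standard counterexample $-cx|x|^{-2}$ does not decide it, since this field is in weak $L^d$ but not in $L^d_{loc}$.

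(3) Weak existence needs less than uniqueness. Krylov \cite{K1} proved it for $\frac dp+\frac1q\le1$ and $p\ge q$, and showed that it can fail when $\frac dp+\frac1q>1$. For $p<q$ his theorem concerns the smaller space $L^p(\R^d;L^q([0,T]))$. Butkovsky and Gallay \cite{BG} proved weak existence in $L^p_q$ whenever $\frac dp+\frac1q<1$. These results leave the segment $\frac dp+\frac1q=1$, $d\le p<d+1$, which ends at the same point $(d,\infty)$.

\medskip
We settle the cases left open in (2) and (3). Our starting point is the method of Wang \cite{W} for density dependent SDEs, in which the density of the solution is estimated in $L^k$ through its Duhamel formula.

Section 2 contains the two main theorems and the idea of their proofs. In Section 3 we prove a heat kernel estimate and deduce a density bound for It\^o processes. The main theorems are proved in Sections 4 and 5. Section 6 extends the counterexamples to other critical spaces and to the Fokker--Planck equation.

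\section{Main results and idea of proof}

Let $\mathscr P$ be the set of probability measures on $\R^d$, and let $\ell_\xi$ denote the density of a random variable $\xi$. We write
$$g_t(x):=(2\pi t)^{-\frac d2}\e^{-\frac{|x|^2}{2t}},\qquad P_t\mu:=g_t*\mu .$$
In both theorems, $p\in[1,\infty)$ and $q\in[1,\infty]$.

\subsection{Weak existence}

\begin{thm}\label{T1}
\begin{enumerate}
\item[$(1)$] Let $p>d$ and $\frac dp+\frac1q\le1$. For any $b\in L^p_q$ and $\nu\in\mathscr P$, \eqref{E} has a weak solution with initial distribution $\nu$. There is a constant $c=c(d,p)$ such that for every weak solution, $\ell_{X_t}$ exists for a.e.\ $t$ and
\begin{equation}\label{AP}
\int_0^T\|\ell_{X_t}\|_{L^{\frac p{p-1}}}^{\frac pd}\d t+\E\int_0^T|b_t(X_t)|\,\d t\le c\Big(\sqrt T+\int_0^T\|b_t\|_{L^p}^{\frac p{p-d}}\d t\Big).
\end{equation}
\item[$(2)$] For any other $(p,q)$, in particular for $(d,\infty)$, there is a compactly supported $b\in L^p_q\cap L^d_\infty$ such that \eqref{E} has no weak solution, whatever the initial distribution.
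\end{enumerate}
\end{thm}

\subsection{Weak uniqueness}

\begin{thm}\label{T2}
\begin{enumerate}
\item[$(1)$] Let $p>d$ and $\frac dp+\frac2q\le1$. For any $b\in L^p_q$ and $\nu\in\mathscr P$, weak existence and weak uniqueness hold for \eqref{E}.
\item[$(2)$] For any other $(p,q)$, in particular for $(d,\infty)$, and any $\kappa\in(0,1)$, there is a compactly supported $b\in L^p_q\cap L^d_\infty$ such that for every $\nu\in\mathscr P$, \eqref{E} has two weak solutions with initial distribution $\nu$ and different laws. Moreover, every weak solution satisfies
\begin{equation}\label{KE}
\E\int_0^T|f_t(X_t)|\,\d t\le c\|f\|_{L^{p_1}_{q_1}}\qquad\text{whenever}\quad\frac d{p_1}+\frac2{q_1}\le2-\kappa,
\end{equation}
with $c$ independent of $f$ and of the solution.
\end{enumerate}
\end{thm}

The main new assertions are Theorem \ref{T1}(1) on the segment in Remark 1.1(3), and the second parts of both theorems at $(d,\infty)$. Theorem \ref{T2}(1) is essentially known. We include its short proof, which needs no a priori condition on the solutions, to complete the classification.

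By the Yamada--Watanabe theorem, pathwise uniqueness also fails for the drift in Theorem \ref{T2}(2). This drift depends on $\kappa$, and we make no claim about uniqueness among solutions that satisfy \eqref{KE} for all $\kappa>0$. Well-posedness in that class is ruled out by Theorem \ref{T1}(2).

\subsection{Idea of proof}

For $p\in(d,\infty)$ we always write
$$k:=\frac p{p-1}\in(1,2),\qquad r:=\frac pd\in(1,\infty).$$
The density of a solution obeys the Duhamel formula
$$\ell_{X_t}=P_t\nu-\int_0^t{\rm div}\,P_{t-s}(b_s\ell_{X_s})\,\d s.$$
In \cite{W}, taking $L^k$-norms in such a formula gives a priori bounds and a contraction. With the Hardy--Littlewood--Sobolev inequality this reaches the line $\frac dp+\frac2q=1$. To go further, we apply the underlying interpolation $s\mapsto P_{t-s}\ell_{X_s}$ to the nonlinear functional $\|\cdot\|_{L^k}^r$, and integrate in $t$ before taking a supremum in space. Since $\nabla g_t$ is odd, the contributions of the different scales telescope. For $K:=\E\int_0^T|b_t(X_t)|\d t$ and $\frac dp+\frac1q=1$, the outcome is
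$$K\le c\|b\|_{L^p_q}(\sqrt T+K)^{\frac1r},$$
which bounds $K$ because $r>1$.

At the endpoint we would have $r=1$, and the norm of $b$ need not be small on short time intervals. In fact, any number of parabolically rescaled copies of a drift can be run one after another without increasing its $L^d_\infty$-norm. We exploit this by taking $b$ to be the fixed point of a map that inserts $N$ copies of spatial scale $\theta$ into a fixed field.
\begin{enumerate}
\item[1)] If $N\theta$ is large enough and the particle is steered into each copy, the drift accumulates infinite variation. Then no solution exists.
\item[2)] If $N\theta<1$, solutions exist. We let each copy push the particle left or right according to a vote among its own sub-copies. The vote corrects the errors caused by the noise, so a sign chosen at infinitely small scales survives to scale one.
\end{enumerate}
The error correction in 2) is borrowed from von Neumann's construction of reliable circuits from unreliable components \cite{vN}.

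\section{Heat kernel estimates}

In this section $p\in(d,\infty)$, and $c,c'$ denote positive constants that depend only on $d,p$ and may change from line to line. For $\mu\in\mathscr P$ and $h>0$, let
$$D_h\mu(x):=\|P_h\mu\|_{L^k}^{r-k}\,\big|\nabla P_h\big\{(P_h\mu)^{k-1}\big\}(x)\big|.$$
The supremum of $D_h\mu$ can be of order $h^{-1}$ for all $h$, as it is for a Dirac measure. At a fixed point $x$, however, the integral in $h$ converges.

\begin{lem}\label{L1}
For all $\mu\in\mathscr P$ and $x\in\R^d$, $\ \int_0^\infty D_h\mu(x)\,\d h\le c$.
\end{lem}

\begin{proof}
By translation we take $x=0$. Let $m:=k\wedge r>1$.

(a) Put $g:=g_1$, $f:=P_1\mu$ and
$$M:=\int\e^{-|z|}\mu(\d z),\qquad A:=\int|z|\e^{-|z|}\mu(\d z).$$
We first prove
\begin{equation}\label{D1}
D_1\mu(0)\le cAM^{m-2}.
\end{equation}
As $yg(y)$ is odd,
\begin{equation}\label{I}
I:=|\nabla P_1(f^{k-1})(0)|\le\frac12\int|y|g(y)\,\big|f(y)^{k-1}-f(-y)^{k-1}\big|\,\d y.
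\end{equation}
The identity $g(y+z)=\e^{-2\langle y,z\rangle}g(y-z)$ gives
$$|g(y-z)-g(y+z)|\le2|y||z|\{g(y-z)+g(y+z)\}.$$
Since $\e^{|z|}\le\e^{|y|}\e^{|y\pm z|}$ and $|y|^2\e^{|y|}g(y)^{k-1}$ is bounded, it follows that
\begin{equation}\label{ODD}
\int|y|g(y)^{k-1}|f(y)-f(-y)|\,\d y\le cA.
\end{equation}
Because $0<k-1<1$, for $u,v>0$ we have the two bounds
$$|u^{k-1}-v^{k-1}|\le|u-v|^{k-1},\qquad|u^{k-1}-v^{k-1}|\le|u-v|(u\vee v)^{k-2}.$$
Insert the first one in \eqref{I}. H\"older's inequality for the finite measure $|y|g(y)\d y$, together with $g\le g^{k-1}$ and \eqref{ODD}, yields $I\le cA^{k-1}$.

Next, $g(y-z)+g(y+z)\ge2g(y)g(z)$, so $f(y)\vee f(-y)\ge g(y)f(0)$. The second bound and \eqref{ODD} then yield $I\le cAf(0)^{k-2}$. From $\e^{-|z|}\le|z|\e^{-|z|}+cg(z)$ we get $M\le c\{A\vee f(0)\}$. Hence
$$I\le cA\{A\vee f(0)\}^{k-2}\le cAM^{k-2}.$$
Finally, $\|f\|_{L^k}\le\|g\|_{L^k}$, while H\"older's inequality gives
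$$c\|f\|_{L^k}\ge\int\e^{-|y|}f(y)\,\d y=\iint\e^{-|y+z|}g(y)\,\d y\,\mu(\d z)\ge c'M.$$
Using the upper bound if $r\ge k$ and the lower bound if $r<k$, we obtain $\|f\|_{L^k}^{r-k}\le cM^{m-k}$. This proves \eqref{D1}.

(b) Let $\mu^h$ be the image of $\mu$ under $z\mapsto z/\sqrt h$. Then $P_h\mu(y)=h^{-d/2}P_1\mu^h(y/\sqrt h)$. Since
$$\frac d{2p}(r-k)+\frac12+\frac d2(k-1)=1,$$
we have $D_h\mu(0)=h^{-1}D_1\mu^h(0)$. Let $M(h)\in(0,1]$ and $A(h)$ be the quantities of step (a) for $\mu^h$. Differentiating $M(h)=\int\e^{-|z|/\sqrt h}\mu(\d z)$ gives $A(h)=2hM'(h)$. By \eqref{D1},
$$\int_0^\infty D_h\mu(0)\,\d h\le2c\int_0^\infty M'(h)M(h)^{m-2}\,\d h\le\frac{2c}{m-1}.\qedhere$$
\end{proof}

\begin{lem}\label{L2}
Let $X_t=X_0+\int_0^t\xi_s\d s+W_t$, where $\xi$ is progressively measurable and $\E\int_0^T|\xi_s|\d s<\infty$. Then $\ell_{X_t}$ exists for a.e.\ $t$, and
\begin{equation}\label{DE}
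\int_0^T\|\ell_{X_t}\|_{L^k}^r\,\d t\le c\Big(\sqrt T+\E\int_0^T|\xi_s|\,\d s\Big).
\end{equation}
\end{lem}

\begin{proof}
Let $\mu_s$ be the law of $X_s$. Fix $t\in(0,T]$ and $\delta>0$, and put $f_s:=P_{t+\delta-s}\mu_s$ for $s\in[0,t]$. It\^o's formula for $g_{t+\delta-s}(y-X_s)$ gives the Duhamel formula
\begin{equation}\label{DU}
f_s(y)=P_{t+\delta}\mu_0(y)-\int_0^s\E\big\langle\xi_u,\nabla g_{t+\delta-u}(y-X_u)\big\rangle\,\d u.
\end{equation}
The integrand has $L^k$-norm at most $\|\nabla g_\delta\|_{L^k}\E|\xi_u|$, so $s\mapsto f_s$ is absolutely continuous in $L^k$. The functional $\|\cdot\|_{L^k}^r$ is $C^1$ on $L^k\setminus\{0\}$, with derivative $r\|f\|_{L^k}^{r-k}f^{k-1}$ at $f>0$. Thus for a.e.\ $s$,
\begin{align*}
\frac{\d}{\d s}\|f_s\|_{L^k}^r&=r\|f_s\|_{L^k}^{r-k}\,\E\big\langle\xi_s,\nabla P_{t+\delta-s}(f_s^{k-1})(X_s)\big\rangle\\
&\le r\,\E\big[|\xi_s|\,D_{t+\delta-s}\mu_s(X_s)\big].
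\end{align*}
Since $\|f_0\|_{L^k}^r\le\|g_t\|_{L^k}^r=ct^{-1/2}$, we obtain
$$\|P_\delta\mu_t\|_{L^k}^r\le ct^{-\frac12}+r\int_0^t\E\big[|\xi_s|\,D_{t+\delta-s}\mu_s(X_s)\big]\,\d s.$$
Integrate over $t\in[0,T]$. In the last term, integrate first in $t$ with $s$ and the sample point fixed, and apply Lemma \ref{L1} to $(\mu_s,X_s)$. This proves \eqref{DE} with $P_\delta\mu_t$ in place of $\ell_{X_t}$.

As $\delta\downarrow0$, the norm $\|P_\delta\mu_t\|_{L^k}$ increases. If its limit is finite, weak compactness in $L^k$ shows that $\mu_t$ has a density, whose norm is this limit. Monotone convergence completes the proof.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\begin{proof}[Proof of Theorem \ref{T1}(1)]
Since $T<\infty$, we may decrease $q$ and assume $q=\frac p{p-d}$. Then $\frac1q+\frac1r=1$, and $L^k_r$ is the dual of $L^p_q$.

(a) Let $X$ be a weak solution, and put
$$\tau_n:=T\wedge\inf\Big\{t:\int_0^t|b_s(X_s)|\d s\ge n\Big\},\qquad K_n:=\E\int_0^{\tau_n}|b_s(X_s)|\,\d s\le n.$$
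The process $Z_t:=X_0+\int_0^{t\wedge\tau_n}b_s(X_s)\d s+W_t$ agrees with $X$ up to time $\tau_n$. By H\"older's inequality, Lemma \ref{L2} and Young's inequality,
$$K_n\le\E\int_0^T|b_t(Z_t)|\,\d t\le c\|b\|_{L^p_q}(\sqrt T+K_n)^{\frac1r}\le\frac12(\sqrt T+K_n)+c'\|b\|_{L^p_q}^q.$$
Letting $n\to\infty$ bounds the second term of \eqref{AP}. Lemma \ref{L2} then applies to $X$ and bounds the first term.

(b) Choose smooth compactly supported $b^n\to b$ in $L^p_q$, and let $X^n$ solve \eqref{E} with drift $b^n$ and initial distribution $\nu$. By \eqref{AP}, there is a constant $C$ such that
\begin{equation}\label{KN}
\E\int_0^T|f_t(X^n_t)|\,\d t\le C\|f\|_{L^p_q},\qquad n\ge1,\ f\in L^p_q.
\end{equation}
For fixed $j$, the processes $\int_0^\cdot b^j_s(X^n_s)\d s$ are Lipschitz uniformly in $n$, and
\begin{equation}\label{NJ}
\E\sup_{t\le T}\Big|X^n_t-X^n_0-W_t-\int_0^tb^j_s(X^n_s)\,\d s\Big|\le C\|b^n-b^j\|_{L^p_q}.
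\end{equation}
Hence $(X^n,W)$ is tight in the space of continuous paths. Let $(X,W)$ be a limit in law along a subsequence. Independence passes to the limit, so $W$ is a Brownian motion for the filtration generated by $(X,W)$.

Estimate \eqref{KN} holds for $X$ when $f$ is continuous with compact support. By duality, the occupation measure of $X$ has a density in $L^k_r$, so \eqref{KN} holds for $X$ and all $f\in L^p_q$. In particular $\E\int_0^T|b_t(X_t)|\d t<\infty$. Passing to the limit in \eqref{NJ}, and applying \eqref{KN} to $X$ and $b-b^j$, we get
$$\E\sup_{t\le T}\Big|X_t-X_0-W_t-\int_0^tb_s(X_s)\,\d s\Big|\le2C\|b-b^j\|_{L^p_q}.$$
Letting $j\to\infty$ shows that $(X,W)$ is a weak solution.
\end{proof}

We now set up the construction used for both counterexamples. It suffices to treat
\begin{equation}\label{EY}
\d Y_t=B_t(Y_t)\,\d t+\vv\,\d W_t,\qquad t\in[-1,1],
\end{equation}
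for one $\vv>0$, with $B_t=0$ for $t<0$. Indeed, with $\lambda:=\vv^{-1}\sqrt{T/2}$, the substitution
\begin{equation}\label{SC}
X_t=\lambda Y_{-1+2t/T},\qquad b_t(x)=\tfrac{2\lambda}TB_{-1+2t/T}(x/\lambda)
\end{equation}
turns \eqref{EY} into \eqref{E}. For any weak solution of \eqref{EY}, $Y_0$ has a strictly positive density and is independent of
$$W^\vv:=(\vv(W_t-W_0))_{t\in[0,1]}.$$

Let $N\ge2$ and $\theta>0$ satisfy $N\theta^2<1$. Divide $[0,1]$ into consecutive disjoint intervals
$$J_0,\ I_1,\ J_1,\ \dots,\ I_N,\ J_N,$$
where $I_j=[s_j,s_j+\theta^2]$ and the $J_j$ have equal length. Let $V_t$, $t\in\bigcup_jJ_j$, be a Borel family of vector fields that is bounded in $C_c^\infty(\R^d;\R^d)$. For a field $U$ on $[0,1]\times\R^d$, define
$$(\Phi U)_t(x):=\begin{cases}V_t(x),&t\in J_0\cup\dots\cup J_N,\\ \theta^{-1}U_{(t-s_j)/\theta^2}(x/\theta),&t\in I_j,\ 1\le j\le N.\end{cases}$$

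The images of the $J_j$ under $n$-fold compositions of the maps $t\mapsto s_i+\theta^2t$ are called gaps of generation $n$. There are $(N+1)N^n$ of them, each of length at most $\theta^{2n}$. The gaps of all generations are disjoint and cover $[0,1]$ up to a null set. The pointwise limit $B:=\lim_n\Phi^n0$ satisfies $B=\Phi B$ and vanishes at times outside the gaps. On a gap of generation $n$,
\begin{equation}\label{BN}
B_t=\theta^{-n}V_s(\theta^{-n}\,\cdot)\quad\text{for some }s,\qquad\text{so}\quad\|B_t\|_{L^p}\le c\,\theta^{-n(1-\frac dp)}.
\end{equation}
Hence $B$ has compact support, and $B\in L^p_\infty$ for all $p\le d$. For $p\in(d,\infty]$ and $q<\infty$,
\begin{equation}\label{MEM}
B\in L^p_q\qquad\text{provided}\qquad N\theta^{2-q(1-\frac dp)}<1.
\end{equation}

Let $w:[0,1]\to\R^d$ be continuous with $w_0=0$. A continuous $y:[0,1]\to\R^d$ is called a $(U,w)$-path if
$$\int_0^1|U_s(y_s)|\,\d s<\infty,\qquad y_t=y_0+\int_0^tU_s(y_s)\,\d s+w_t,\quad t\in[0,1].$$
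For $1\le j\le N$ and $t\in[0,1]$, put
$$y^{(j)}_t:=\theta^{-1}y_{s_j+\theta^2t},\qquad w^{(j)}_t:=\theta^{-1}(w_{s_j+\theta^2t}-w_{s_j}).$$
If $y$ is a $(\Phi U,w)$-path, then $y^{(j)}$ is a $(U,w^{(j)})$-path. Given $\rho>0$, define
\begin{align*}
G_0&:=\Big\{w:\ \sup_{s,t}|w_t-w_s|\le\rho\Big\},\\
G_{n+1}&:=\big\{w\in G_0:\ w^{(j)}\notin G_n\text{ for at most one }j\big\}.
\end{align*}
By induction, these sets are closed and decreasing. Let $G:=\bigcap_nG_n$.

\begin{lem}\label{L3}
For any $\rho>0$ there is $\vv>0$ such that $\P(W^\vv\in G)\ge1-N^{-2}$.
\end{lem}

\begin{proof}
Let $\pi_n:=\P(W^\vv\notin G_n)$, and choose $\vv$ with $\pi_0\le\frac12N^{-2}$. By Brownian scaling, the paths $(W^\vv)^{(j)}$, $1\le j\le N$, are mutually independent and each has the law of $W^\vv$. A union bound gives $\pi_{n+1}\le\pi_0+\frac12N^2\pi_n^2$. Hence $\pi_n\le N^{-2}$ for all $n$.
\end{proof}

\begin{lem}\label{L4}
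Let $w\in G_0$, $0\le s\le t\le1$ and $a>0$.
\begin{enumerate}
\item[$(1)$] Let $y$ be a $(U,w)$-path, where $U_u$ is $L$-Lipschitz for $u\in(s,t)$. If $\dot x_u=U_u(x_u)$ and $x_s=y_s$, then $|y_t-x_t|\le\e^L\rho$.
\item[$(2)$] Let $z$ consist of some of the coordinates of a $(U,w)$-path $y$. Assume that, for $u\in[s,t]$, the corresponding coordinates of $U_u(y_u)$ vanish whenever $|z_u|\ge a$. Then $|z_t|\le(|z_s|\vee a)+\rho$. If $z$ is scalar, then also
$$z_t\ge\{z_s\wedge(-a)\}-\rho,\qquad\text{and}\qquad z_t\ge z_s-\rho\ \text{ if }\ z_s>a+\rho.$$
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) is Gronwall's inequality. In (2), $z$ moves by at most $\rho$ during any time interval on which $|z|\ge a$. For the first two bounds, apply this after the last time at which $|z|\le|z_s|\vee a$, respectively $z\ge z_s\wedge(-a)$. If $z_s>a+\rho$, the same observation shows that $z$ cannot reach $a$, which gives the third bound.
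\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(2)]
(a) Either $p\le d$, or $p>d$ and $q(1-\frac dp)<1$. Take $\theta:=\frac2{N-1}$, with $N$ so large that $\theta\le\frac18$, $N\theta^2<1$, and the condition in \eqref{MEM} holds if $p>d$.

Fix $z_0\in\R^d$ with $|z_0|=\frac32\theta$. Fix a smooth function $\zeta$ equal to $1$ on $\{|x|\le2\}$ and to $0$ on $\{|x|\ge3\}$. Let
$$V_t(x):=-\Lambda\zeta(x)(x-z_0),\qquad\text{where }\ 3\e^{-\Lambda|J_0|}\le\theta/4.$$
Then $B\in L^p_q\cap L^d_\infty$. Over each $J_j$, the flow of $V$ maps $\{|x|\le2\}$ into $\{|x-z_0|\le\theta/4\}$. Choose $\rho>0$ with $\e^L\rho\le\theta/4$, where $L$ is the Lipschitz constant of $V$.

(b) Let $w\in G_0$, and let $y$ be a $(B,w)$-path with $1\le|y_0|\le2$. Suppose that $|y|\le2$ at the start of $J_{j-1}$. Lemma \ref{L4}(1) gives $|y_{s_j}-z_0|\le\theta/2$. On $I_j$ the drift vanishes for $|x|\ge3\theta$, so Lemma \ref{L4}(2) gives $|y|\le3\theta+\rho\le2$ at the start of $J_j$. By induction on $j$,
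\begin{equation}\label{IN}
1\le|y^{(j)}_0|\le2,\qquad1\le j\le N.
\end{equation}

(c) Write $S(y):=\int_0^1|B_t(y_t)|\d t$. We claim that $S(y)\ge2^{n-1}$ whenever $w\in G_n$ and $y$ is a $(B,w)$-path with $1\le|y_0|\le2$. For $n=0$,
$$S(y)\ge|y_0|-|y_{s_1}|-\rho\ge1-2\theta-\rho\ge\tfrac12.$$
Assume the claim for $n$, and let $w\in G_{n+1}$. By \eqref{IN}, the claim applies to at least $N-1$ of the paths $y^{(j)}$. Therefore
$$S(y)\ge\theta\sum_{j=1}^NS(y^{(j)})\ge\theta(N-1)2^{n-1}=2^n.$$

It follows that for $w\in G$ there is no $(B,w)$-path with $1\le|y_0|\le2$. Take $\vv$ from Lemma \ref{L3}. For any weak solution of \eqref{EY}, the event $\{1\le|Y_0|\le2,\ W^\vv\in G\}$ would have positive probability, while $Y|_{[0,1]}$ is almost surely a $(B,W^\vv)$-path. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T2}(1)]
Existence follows from Theorem \ref{T1}(1). For uniqueness, we may decrease $q$ so that $\frac dp+\frac2q=1$; then $q<\infty$. Let $X,\bar X$ be weak solutions with the same initial distribution. By \eqref{AP}, $u(t):=\|\ell_{X_t}-\ell_{\bar X_t}\|_{L^k}$ belongs to $L^r([0,T])$.

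Subtract the formulas \eqref{DU} for $X$ and $\bar X$ at $s=t$, and let $\delta\downarrow0$. Since $\|\nabla g_h\|_{L^k}=ch^{\frac1q-1}$, we get
$$u(t)\le c\int_0^t(t-s)^{\frac1q-1}\|b_s\|_{L^p}\,u(s)\,\d s\qquad\text{for a.e. }t.$$
Suppose $u=0$ a.e.\ on $[0,t_0]$. As $\frac1r+\frac1q<1$, the Hardy--Littlewood--Sobolev and H\"older inequalities give
$$\|u\|_{L^r([t_0,t_1])}\le c\,\|1_{[t_0,t_1]}b\|_{L^p_q}\|u\|_{L^r([t_0,t_1])}.$$
Since $q<\infty$, we can divide $[0,T]$ into finitely many intervals on which $c\|1_{[t_0,t_1]}b\|_{L^p_q}<1$. Thus $u=0$ a.e., and by continuity $X_t$ and $\bar X_t$ have the same law for all $t$.

The same argument applies on any interval $[s,T]$. A weak solution remains one on $[s,T]$ when $\P$ is multiplied by a bounded positive density that is measurable at time $s$. So the usual induction, as in \cite[Theorem 4.4.2]{EK}, identifies all finite-dimensional distributions.
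\end{proof}

For the second assertion, either $p\le d$, or $p>d$ and $q(1-\frac dp)<2$. We use the construction of Section 4 with $N=4$. Take $\theta$ so small that
\begin{equation}\label{TH}
4\theta^\kappa<1,
\end{equation}
and that the condition in \eqref{MEM} holds if $p>d$. In particular $4\theta<1$, so for any choice of $V$ we have $B\in L^p_q\cap L^d_\infty\cap L^\infty_1$.

Write $x=(x^1,x')\in\R\times\R^{d-1}$. Let $\mathscr D$ be the group of increasing smooth diffeomorphisms of $\R$ that equal the identity outside $[-5,5]$. For $\varphi\in\mathscr D$, the maps $\varphi_s:=(1-s)\,{\rm id}+s\varphi$, $s\in[0,1]$, form the flow of $v_s:=(\varphi-{\rm id})\circ\varphi_s^{-1}$. Fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $[-6,6]$ and to $0$ outside $(-7,7)$. Fix $\Lambda$ with $6\e^{-\Lambda}\le\theta/2$, and put
$$U^\varphi_s(x):=\zeta(|x'|)\big(v_s(x^1),\,-\Lambda\zeta(x^1)x'\big),\qquad s\in[0,1].$$
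On $Q:=\{|x^1|\le6,\ |x'|\le6\}$, the time-one flow of $U^\varphi$ is
\begin{equation}\label{FL}
(x^1,x')\mapsto(\varphi(x^1),\e^{-\Lambda}x').
\end{equation}

Let $\eta:=0.1$, and let $[\alpha_j,\beta_j]$, $j=1,2,3,4$, be the intervals
$$[-2,2],\qquad[-4,0],\qquad[0,4],\qquad[-2,2].$$
Choose $\psi_j\in\mathscr D$ such that
$$\psi_j([\alpha_j,\beta_j])=[-\theta,\theta],\qquad\psi_j([\alpha_j-\eta,\beta_j+\eta])=[-5\theta,5\theta],$$
and let $\psi_0=\psi_5={\rm id}$. On $J_j$, with left endpoint $t_j$, define
$$V_t:=|J_j|^{-1}\,U^{\psi_{j+1}\circ\psi_j^{-1}}_{(t-t_j)/|J_j|},\qquad0\le j\le4.$$
The flow of $V$ over $J_j$ is then given on $Q$ by \eqref{FL}, with $\varphi=\psi_{j+1}\circ\psi_j^{-1}$.

Let $\mathscr U$ be the class of Borel fields on $[0,1]\times\R^d$ that vanish for $|x'|\ge7$ and whose first component vanishes for $|x^1|\ge5$. It contains each $U^\varphi$ and is preserved by $\Phi$. For $\sigma\in\{+,-\}$, we say that $(U,w)$ has sign $\sigma$ if every $(U,w)$-path satisfies
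$$\sigma y^1_0\ge-1,\quad|y'_0|\le1\qquad\Longrightarrow\qquad\sigma y^1_1\ge1.$$

\begin{lem}\label{L5}
The following holds for all sufficiently small $\rho\in(0,\frac12]$. Let $U\in\mathscr U$ and $w\in G_0$. If $(U,w^{(j)})$ has sign $\sigma$ for at least three indices $j$, then $(\Phi U,w)$ has sign $\sigma$.
\end{lem}

\begin{proof}
Let $L$ be a common Lipschitz constant of the $V_t$ and the $\psi_j^{-1}$. We require $\e^L\rho\le\theta/2$ and $L\e^L\rho<\eta$. Replacing $x^1$ by $-x^1$ exchanges the two signs, and it exchanges the second and third intervals. So it suffices to treat $\sigma=+$, provided that we allow $[-4,0]$ and $[0,4]$ to occur in either order. Call $j$ correct if $(U,w^{(j)})$ has sign $+$.

(a) Let $y$ be a $(\Phi U,w)$-path with $y^1_0\ge-1$ and $|y'_0|\le1$. Apply Lemma \ref{L4}(2) to $y^1$ with $a=5$. It shows that $y^1\ge-6$ at all times, and that $y^1_1\ge5$ if $y^1\ge6$ at some time. We may therefore assume $|y^1|\le6$ throughout.

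If $y\in Q$ at the start of $J_{j-1}$, then \eqref{FL} and Lemma \ref{L4}(1) give
\begin{equation}\label{TR}
|y'_{s_j}|\le\theta.
\end{equation}
Lemma \ref{L4}(2) then gives $|y'|\le7\theta+\rho\le6$ on $I_j$. By induction, $y\in Q$ at the start of every $J_j$, and \eqref{TR} holds for $1\le j\le4$.

(b) Define the entrance and exit values
$$a_j:=\psi_j^{-1}(y^1_{s_j}),\qquad e_j:=\psi_j^{-1}(y^1_{s_j+\theta^2}),\qquad1\le j\le4,$$
and put $e_0:=y^1_0\ge-1$ and $a_5:=y^1_1$. They obey four rules:
\begin{enumerate}
\item[(i)] $a_{j+1}\ge e_j-\eta$ for $0\le j\le4$;
\item[(ii)] $e_j\ge\{a_j\wedge(\alpha_j-\eta)\}-\eta$;
\item[(iii)] if $a_j\ge\beta_j+2\eta$, then $e_j\ge a_j-\eta$;
\item[(iv)] if $j$ is correct and $a_j\ge\alpha_j$, then $e_j\ge\beta_j$.
\end{enumerate}
Rule (i) follows from \eqref{FL} and Lemma \ref{L4}(1). Rules (ii) and (iii) follow from Lemma \ref{L4}(2) on $I_j$ with $a=5\theta$; for (iii), note that $\psi_j^{-1}(5\theta+\rho)<\beta_j+2\eta$. Rule (iv) is the definition of the sign, applied to $y^{(j)}$ with the help of \eqref{TR}.

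(c) Let $j_-$ and $j_+$ be the indices of $[-4,0]$ and $[0,4]$, so that $\{j_-,j_+\}=\{2,3\}$. Rule (i) is used between consecutive intervals without further mention.

$(c_1)$ Suppose that $1$ and $j_+$ are both correct. Then $a_1\ge-1.1$, so $e_1\ge2$ by (iv). If $j_-=2$, rule (iii) gives $e_2\ge1.8$. In either order $a_{j_+}\ge1.7$, so $e_{j_+}\ge4$ by (iv). If $j_-=3$, rule (iii) gives $e_3\ge3.8$. In either order $a_4\ge3.7$, and (iii) gives $e_4\ge3.6$.

$(c_2)$ Otherwise, $j_-$ and $4$ are both correct. Rule (ii) gives $e_1\ge-2.2$, and also $e_2\ge-2.4$ if $j_+=2$. In either order $a_{j_-}\ge-2.5$, so $e_{j_-}\ge0$ by (iv). If $j_+=3$, rule (ii) gives $e_3\ge-0.2$. In either order $a_4\ge-0.3$, and (iv) gives $e_4\ge2$.

In both cases $y^1_1=a_5\ge1.9$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(2)]
(a) Choose $\varphi^\pm\in\mathscr D$ with $\varphi^+(-1)=2$ and $\varphi^-(1)=-2$, and put $U^\pm:=U^{\varphi^\pm}$. If $\rho$ is small, then $(U^\pm,w)$ has sign $\pm$ for all $w\in G_0$. This follows from \eqref{FL} and Lemma \ref{L4}(1) when $y_0\in Q$, and from Lemma \ref{L4}(2) when $\pm y^1_0>6$. Fix such a $\rho$ for which Lemma \ref{L5} also holds, and take $\vv$ from Lemma \ref{L3}.

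Let $B^{n,\pm}:=\Phi^nU^\pm$, extended by zero to $t<0$. By Lemma \ref{L5} and induction,
\begin{equation}\label{SG}
(B^{n,\pm},w)\text{ has sign }\pm\text{ for all }w\in G_n.
\end{equation}
The map $\Phi$ is a contraction on $L^\infty_1$ with ratio $4\theta$, so
\begin{equation}\label{CV}
\int_0^1\|B^{n,\pm}_t-B_t\|_\infty\,\d t=(4\theta)^n\int_0^1\|U^\pm_t-B_t\|_\infty\,\d t\to0.
\end{equation}

(b) Fix $\nu\in\mathscr P$. Each $B^{n,\pm}$ is bounded and Lipschitz in $x$. Let $Y^{n,\pm}$ solve \eqref{EY} with this drift and $Y^{n,\pm}_{-1}\sim\nu$. By \eqref{CV}, the functions $t\mapsto\|B^{n,\pm}_t\|_\infty$ are uniformly integrable, so $(Y^{n,\pm},W)$ is tight. The map $y\mapsto\int_{-1}^\cdot B_s(y_s)\d s$ is continuous on path space, by dominated convergence. Together with \eqref{CV}, this shows that subsequential limits in law are weak solutions of \eqref{EY}. Choose one limit $Y^\pm$ for each sign.

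Let $E:=\{|x^1|\le1,\ |x'|\le1\}$. At time $0$, all these processes lie in $E$ with the same probability $\pi>0$. The sets
$$F^\pm:=\{y:\ y_0\in E,\ \pm y^1_1\ge1\}$$
are closed. By \eqref{SG}, Lemma \ref{L3} and the portmanteau theorem,
\begin{equation}\label{PM}
\P(Y^\pm\in F^\pm)\ge\pi\,\P(W^\vv\in G)\ge\tfrac{15}{16}\,\pi.
\end{equation}
Since $F^+$ and $F^-$ are disjoint subsets of $\{y_0\in E\}$, we also have $\P(Y^-\in F^+)\le\frac1{16}\pi$. Hence $Y^+$ and $Y^-$ have different laws.

(c) It remains to prove \eqref{KE} for an arbitrary weak solution $Y$. We combine Girsanov's theorem with H\"older's inequality, as in \cite{W}. The condition in \eqref{KE} forces $p_1,q_1>1$. Let $J$ be a gap of generation $n$ with left endpoint $a$. By \eqref{BN},
$$\int_J\|B_t\|_\infty^2\,\d t\le\|V\|_\infty^2.$$
So there is a probability measure $\Q$ under which $(Y_t-Y_a)/\vv$, $t\in J$, is a Brownian motion independent of $Y_a$. Each moment of $\d\P/\d\Q$ under $\Q$ is bounded uniformly in $J$ and $Y$. H\"older's inequality gives
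$$\E|f_t(Y_t)|\le c\,(t-a)^{-\frac d{2p_1}}\|f_t\|_{L^{p_1}},\qquad t\in J,\ t>a.$$
The same bound holds on $(-1,0)$ with $a=-1$.

Let $q_1'$ be conjugate to $q_1$, and put $\gamma:=\frac{dq_1'}{2p_1}$. Then
$$2(1-\gamma)=q_1'\Big(2-\frac2{q_1}-\frac d{p_1}\Big)\ge\kappa.$$
Summing over all gaps and using \eqref{TH}, we find
$$\sum_J\int_J(t-a)^{-\gamma}\,\d t\le\frac{10}\kappa\sum_{n=0}^\infty(4\theta^\kappa)^n<\infty.$$
H\"older's inequality in time now gives \eqref{KE}.
\end{proof}

\section{Other critical spaces and the Fokker--Planck equation}

At each time, the drifts constructed above consist of a single rescaled smooth bump. Consequently, more spatial regularity at the critical scaling does not restore well-posedness.

Let $\mathbb X$ be a normed space of vector fields in which $C_c^\infty(\R^d;\R^d)$ is continuously embedded. Call $\mathbb X$ critical if
$$\|\lambda f(\lambda\,\cdot)\|_{\mathbb X}=\|f\|_{\mathbb X},\qquad\lambda>0.$$
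Examples are the Lorentz space $L^{d,1}$ and the Sobolev spaces $\dot W^{1,d/2}$ and $\dot H^{d/2-1}$.

\begin{thm}\label{T3}
\begin{enumerate}
\item[$(1)$] The drifts constructed for Theorems \ref{T1}(2) and \ref{T2}(2) satisfy $\sup_{t\in[0,T]}\|b_t\|_{\mathbb X}<\infty$ for every critical space $\mathbb X$.
\item[$(2)$] For the drift constructed for Theorem \ref{T2}(2), the equation
$$\partial_t\mu_t=\tfrac12\Delta\mu_t-{\rm div}(b_t\mu_t)$$
has two different weakly continuous distributional solutions $\mu:[0,T]\to\mathscr P$ with the same smooth compactly supported initial density. Both satisfy $\int_0^T\!\int|b_t|\,\d\mu_t\,\d t<\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
The family $\{V_t\}$ is bounded in $C_c^\infty$, hence in $\mathbb X$. So (1) follows from \eqref{BN} and \eqref{SC}.

For (2), take in \eqref{EY} a smooth initial density supported in $\{|x|\le\frac12\}$. Since $\rho\le\frac12$, we have
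$$\pi\ge\P(\vv|W_0-W_{-1}|\le\rho)\ge\P(W^\vv\in G_0)\ge\tfrac{15}{16}.$$
By \eqref{PM}, the law of $Y^\pm_1$ gives mass greater than $\frac12$ to $\{\pm x^1\ge1\}$, so the two terminal laws differ. After the substitution \eqref{SC}, It\^o's formula shows that both families of marginals solve the equation. The integrability of the drift follows from $b\in L^\infty_1$.
\end{proof}

\end{document}
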